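\documentclass[reqno]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\sect}[1]{\section{#1}\setcounter{equation}{0}}
\renewcommand{\theequation}{\thesection.\arabic{equation}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defn}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\Pf}{\noindent{\bf Proof:} }
\newcommand{\Rk}{\noindent{\bf Remark} }
\newcommand{\qed}{\hspace*{\fill}\rule{3mm}{3mm}\par\medskip}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\sign}{{\rm sign}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}

\begin{document}
\title{Almost Ricci Flat Metrics on Simply Connected $4$-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
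\maketitle

\begin{abstract}
We determine which closed simply connected $4$-manifolds are almost Ricci flat, up to connected sum with copies of $S^2\times S^2$ and, in the spin case, up to homeomorphism. The only obstruction is the bound on the $\hat A$-genus. In particular $S^4$ and $K3\#(S^2\times S^2)$ are almost Ricci flat, and so is every sphere of dimension at least four. The metrics are assembled from noncompact Ricci flat manifolds with fibered geometry at infinity.
\end{abstract}

\sect{Introduction}

By Gromov's theorem \cite{gr1}, a closed manifold whose curvature is small enough compared with its diameter is finitely covered by a nilmanifold. Much less is known when only the Ricci curvature is small. A closed connected manifold $M$ is called {\em almost Ricci flat} if
\[ \inf_g\ \|\Ric_g\|_\infty\,\diam(M,g)^2=0, \]
where we use the operator norm of $\Ric$. In dimensions two and three this is the same as being almost flat, so the first interesting dimension is four.

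Besides almost flat and Ricci flat manifolds, there are two well-known sources of examples in this dimension. Anderson \cite{an} performed surgery on a torus with one short circle factor, using the Riemannian Schwarzschild metric. His examples are collapsed and have infinite fundamental group. Noncollapsed examples come from resolving $T^4/\pm1$ by Eguchi-Hanson metrics of both orientations, a construction suggested by Page and studied by Brendle and Kapouleas \cite{bk}.

There are also topological obstructions. An oriented almost Ricci flat $4$-manifold satisfies the Hitchin-Thorpe inequality $\chi\ge\frac32|\tau|$, where $\chi$ is the Euler number and $\tau$ the signature. If it is spin, an estimate of Gallot and Gromov \cite{ga,gr2} gives $|\hat A|\le2$, that is, $|\tau|\le16$. Kapovitch and Lott \cite{kl} proved a rigidity theorem for this bound. If a spin $4$-manifold with $\hat A\neq0$ is almost Ricci flat through metrics with $\vol/\diam^4$ bounded away from zero, then it is diffeomorphic to a $K3$ surface. Collapsing sequences were studied by Lott \cite{lo}.

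This leaves open whether the volume hypothesis is needed and, more generally, which simply connected $4$-manifolds are almost Ricci flat. As far as we know, the question was open even for $S^4$. We prove the following classification.

\begin{theo}\label{main}
Let $M$ be a closed simply connected smooth $4$-manifold.

(a) If $M$ is not spin, or if $M$ is spin and $|\tau(M)|\le16$, then $M\#j(S^2\times S^2)$ is almost Ricci flat for all sufficiently large $j$. Otherwise it is not almost Ricci flat for any $j$.

(b) If $M$ is spin, then it is homeomorphic to an almost Ricci flat manifold if and only if $|\tau(M)|\le16$.
\end{theo}

The existence statements come from an explicit list of diffeomorphism types.

\begin{theo}\label{list}
Let $M_0$ be $S^4$ or the $K3$ surface. Let $j,k,l\ge0$ be integers with $k\le2l$ and $l\le2k$. Then
\[ M_0\,\#\,j(S^2\times S^2)\,\#\,k\,\CP\,\#\,l\,\CPb \]
is almost Ricci flat.
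\end{theo}

In particular, the signature of an almost Ricci flat $4$-manifold can be arbitrarily large. Moreover, the theorem of Kapovitch and Lott fails without the volume hypothesis.

\begin{coro}\label{k3}
For every $j\ge1$, the simply connected spin manifold $K3\#j(S^2\times S^2)$ is almost Ricci flat and has $\hat A=2$, but it admits no metric of nonnegative scalar curvature.
\end{coro}

Thus a simply connected almost Ricci flat manifold need not carry a Ricci flat metric, or even one with $\Ric\ge0$. The case of $S^4$ also starts an induction on the dimension.

\begin{theo}\label{spheres}
For $n\ge2$, the sphere $S^n$ is almost Ricci flat if and only if $n\ge4$.
\end{theo}

\Rk For non-spin manifolds, some stabilization is needed in Theorem \ref{main}(a), because of the Hitchin-Thorpe inequality. We do not determine how much. That inequality allows $|\tau|/\chi$ to be as large as $2/3$, while for large $\chi$ our examples reach $1/3$.
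\medskip

The construction is related to work of Dai and Wei \cite{dw}, who extended the Hitchin-Thorpe inequality to noncompact Einstein $4$-manifolds with fibered ends. They cut such an end along distant hypersurfaces, which after rescaling form an adiabatic family. The Chern-Simons boundary terms disappear in the limit, and a circle fibration is remembered only through its Euler number. Each such manifold therefore carries a definite, possibly fractional, amount of signature.

We glue in a similar limit. When the fibers are short, the curvature produced by the fibration tends to zero. Hence Ricci flat pieces with fibered ends can be inserted into a collapsed flat region whenever their Euler numbers sum to zero. The fractions then add up to an integer change of signature.

The insertion of a single Schwarzschild metric is Anderson's construction \cite{an}. Foscolo \cite{fo} glued hyperk\"ahler pieces with nonzero Euler numbers to obtain Ricci flat metrics on $K3$. We add three ingredients:
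\begin{itemize}
\item A pair of oppositely oriented Taub-NUT metrics realizes Anderson's surgery with the other framing.
\item The Taub-bolt metric changes the signature.
\item The Kerr metric performs surgery on a short geodesic with nontrivial holonomy. Applied to a suitable flat manifold, it produces $S^4$.
\end{itemize}
The twisted ends of the Kerr metrics, and their splitting into two Taub-NUT metrics, are discussed by Li and Sun \cite{ls}. The fact that surgery on a flat $4$-manifold can give $S^4$ is known in the theory of $2$-knots \cite{hil}. For recent work on the structure of the possible noncompact pieces, see \cite{oz,lz}.

Section 2 recalls the obstructions and the index formulas. Section 3 describes the noncompact pieces, and Section 4 glues them into a flat tube. In Section 5 we find such tubes in $S^4$ and in $K3$. The theorems are proved in Section 6.

\sect{Obstructions and index formulas}

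The following proposition is known \cite{ga,gr2,be}. We include the short proof.

\begin{prop}\label{obs}
Let $M$ be a closed oriented almost Ricci flat $4$-manifold. Then $\chi(M)\ge\frac32|\tau(M)|$. If $M$ is spin, then $|\tau(M)|\le16$.
\end{prop}

\Pf Take a metric with $\diam=1$ and $\|\Ric\|_\infty\le\epsilon\le1$. By Bishop's inequality its volume is bounded by a universal constant. The Gauss-Bonnet and signature formulas give
\begin{equation}\label{ht}
2\chi\pm3\tau=\frac1{4\pi^2}\int_M\Big(2|W^\pm|^2+\frac{S^2}{24}-\frac{|Z|^2}2\Big),
\end{equation}
where $S$ is the scalar curvature and $Z$ the traceless Ricci tensor. The right side is at least $-C\epsilon^2$. Letting $\epsilon\to0$ proves the first claim.

Now let $M$ be spin, and take $L^p$ norms with respect to the normalized volume. The Ricci and diameter bounds give the Sobolev inequality $\|f\|_4\le\|f\|_2+C\|\nabla f\|_2$ with a universal $C$ \cite{ga,be}. If $\psi$ is a harmonic spinor, the Lichnerowicz formula shows that $u=|\psi|$ satisfies $\Delta u\ge-\epsilon u$ weakly. Hence
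\[ \|u\|_{4p}\le(1+C\sqrt{p\epsilon})^{1/p}\|u\|_{2p},\qquad p\ge1. \]
Taking $p=1,2,4,\dots$ yields $\sup|\psi|^2\le e^{C'\sqrt\epsilon}\|\psi\|_2^2$.

Let $\psi_1,\dots,\psi_d$ be an orthonormal basis of the harmonic spinors of one chirality. The function $\sum|\psi_i|^2$ does not depend on the basis. At any given point, the basis can be chosen so that all but two of its members vanish. Averaging gives $d\le2e^{C'\sqrt\epsilon}$, so $d\le2$ for small $\epsilon$. By the index theorem, $|\tau|/8=|\hat A|\le2$. \qed

Next consider an oriented complete $4$-manifold $X$ whose end is asymptotic to
\begin{equation}\label{fb}
dr^2+r^2g_{S^2}+\ell^2\alpha^2.
\end{equation}
Here $\alpha$ is a connection form, with integral $1$ over each fiber, on a circle bundle over $S^2$. Let $e$ be the Euler number of this bundle, that is, the self-intersection of the zero section in the disc bundle with the same oriented boundary. The index formulas of Dai and Wei \cite{dw} say that the Euler form and the $L$-form of $X$ integrate to
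\begin{equation}\label{dwf}
\chi(X)\qquad\mbox{and}\qquad\tau(X)+\frac e3-\sign\,e.
\end{equation}
The last two terms come from the adiabatic limit of the eta invariant.

For $e=\pm1$, these two numbers are $(1,\mp\frac23)$ for the Taub-NUT metric and $(2,\pm\frac13)$ for the Taub-bolt metric. So a pair with Euler numbers $+1$ and $-1$ should change $(\chi,\tau)$ by $(2,0)$ if both members are Taub-NUT, and by $(3,\pm1)$ if one of them is Taub-bolt. This explains the role of the Taub-bolt piece. In Section 4 we identify the glued manifolds directly, since we need their diffeomorphism types.

\sect{Ricci flat metrics with fibered geometry at infinity}

We use three classical families of complete Ricci flat metrics \cite{gh,egh,pa1}. In each of them a parameter $\ell$ measures the length of the circle at infinity. We shall let $\ell\to0$ with all other data fixed. The constant in an estimate $O(\ell)$ may depend on those data.

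Let $R_s$ denote rotation by the angle $s$ in the first two coordinates of $\R^n$, $n\ge3$. The flat models are the {\em tubes}
\[ T(\delta,\beta,\ell)=\big(\{|x|\le\delta\}\times\R\big)\big/\,(x,t)\sim(R_{2\pi\beta}x,\,t+\ell). \]
For $\beta=0$ this is the product of a ball and a circle $S^1_\ell$ of length $\ell$. We write $r=|x|$.

\medskip\noindent{\bf The Schwarzschild metric.} On $\R^2\times S^{n-1}$ it is
\begin{equation}\label{schw}
U^{-1}dr^2+r^2g_{S^{n-1}}+U\,dt^2,\qquad U=1-(r_+/r)^{n-2}.
\end{equation}
Here $r\ge r_+$, and $t$ has period $\ell=4\pi r_+/(n-2)$.

\medskip\noindent{\bf The Kerr metric.} Let $n=3$, $m>0$ and $a\in\R$. Use spherical coordinates $(r,\vartheta,\phi)$, and put
\[ \Sigma=r^2-a^2\cos^2\vartheta,\qquad \Delta=r^2-2mr-a^2,\qquad r_+=m+\sqrt{m^2+a^2}. \]
The Riemannian Kerr metric on $r\ge r_+$ can be written as
\begin{equation}\label{kerr}
dt^2+\frac\Sigma\Delta\,dr^2+(r^2-a^2)g_{S^2}+a^2(d\cos\vartheta)^2-\frac{2mr}\Sigma\big(dt-a\sin^2\!\vartheta\,d\phi\big)^2.
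\end{equation}
It closes up smoothly at $r=r_+$ after the identification $(t,\phi)\sim(t+\ell,\phi+2\pi\beta)$, where
\[ \ell=\frac{4\pi mr_+}{\sqrt{m^2+a^2}},\qquad \beta=-\frac a{\sqrt{m^2+a^2}}. \]
The manifold is $\R^2\times S^2$, with polar coordinates $(r,t)$ on the first factor and spherical coordinates $(\vartheta,\phi-2\pi\beta t/\ell)$ on the second. Every $\ell>0$ and $\beta\in(-1,1)$ occur. For fixed $\beta$, both $m$ and $a$ are proportional to $\ell$.

\medskip\noindent{\bf The Taub-NUT and Taub-bolt metrics.} Let $\alpha_0$ be the standard connection form on the Hopf bundle $S^3\to S^2$, with integral $1$ over each fiber. Put $\nu=\ell/8\pi$. The two metrics are
\begin{equation}\label{nut}
U^{-1}dr^2+(r^2-\nu^2)g_{S^2}+U\ell^2\alpha_0^2,\qquad U=\frac{r^2-2mr+\nu^2}{r^2-\nu^2},\qquad r\ge r_+.
\end{equation}
For Taub-NUT, $m=r_+=\nu$, and the region $\{r\le\rho\}$ is a $4$-ball. For Taub-bolt, $m=5\nu/4$ and $r_+=2\nu$, and this region is the disc bundle of the Hopf bundle.

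\medskip
In all these cases $r_+=O(\ell)$, and the coefficient of $dr^2$ is at most $2r/(r-r_+)$. For the Kerr metric this follows from $\Sigma\le r^2$ and $\Delta\ge r(r-r_+)$. Consequently,
\begin{equation}\label{radial}
\mbox{every point with $r\le\rho$ lies within distance $3\rho$ of $\{r=\rho\}$.}
\end{equation}

\sect{Gluing in the adiabatic limit}

Fix $\delta$ and $\beta$. By a {\em filling} of the tube $T=T(\delta,\beta,\ell)$ we mean a compact Riemannian manifold $N$, defined for all small $\ell$, with the following properties:
\begin{enumerate}
\item[(i)] a collar of $\partial N$ is identified isometrically with a collar of $\partial T$;
\item[(ii)] $\|\Ric_N\|_\infty=O(\ell)$;
\item[(iii)] every point of $N$ lies within distance $3\delta$ of $\partial N$.
\end{enumerate}

Suppose a closed Riemannian manifold contains $T$. Replacing $T$ by a filling gives a smooth metric, and increases $\|\Ric\|_\infty$ by at most $O(\ell)$. The diameter satisfies
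\begin{equation}\label{diam}
\diam_{\rm new}\le\diam_{\rm old}+(6+\pi)\delta+\ell.
\end{equation}
Indeed, $\partial T$ has intrinsic diameter at most $\pi\delta+\ell$. So the part of a path between its first and last points in $T$ can be rerouted along $\partial T$, and (iii) takes care of endpoints in $N$.

\begin{lem}\label{one}
Suppose that $\beta=0$, or that $n=3$ and $|\beta|<1$. Then $T(\delta,\beta,\ell)$ has a filling diffeomorphic to $D^2\times S^{n-1}$. For $\beta=0$ the boundaries are identified by the product structure.
\end{lem}

\Pf Let $g$ be the metric (\ref{schw}) or (\ref{kerr}) with the given $\beta$ and $\ell$, restricted to $\{r\le\delta\}$. Let $g_0=dx^2+dt^2$. Lift both metrics to $\{\delta/2\le r\le\delta\}\times\R$.

The forms $d\cos\vartheta$ and $\sin^2\vartheta\,d\phi$ are smooth on $S^2$. So the formulas show that the coefficients of $g-g_0$ in the coordinates $(x,t)$ are independent of $t$ and are $O(\ell)$ in $C^2$.

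Fix a cutoff function $\zeta(r)$ equal to $1$ for $r\le\delta/2$ and to $0$ for $r\ge3\delta/4$. The metric $\zeta g+(1-\zeta)g_0$ is invariant under the identification. It is Ricci flat for $r\le\delta/2$, flat for $r\ge3\delta/4$, and has curvature $O(\ell)$ in between. Property (iii) follows from (\ref{radial}) with $\rho=\delta/2$. \qed

For $n=3$ and $\beta=0$, this filling performs surgery on the core circle of the tube, with the product framing. Since $\pi_1(SO(3))=\Z_2$, there is exactly one other framing. It is realized by pieces with nontrivial fibrations.

\begin{lem}\label{two}
Let $n=3$. The tube $T(\delta,0,\ell)$ has fillings $N_0$, $N_+$ and $N_-$ with the following topology. The filling $N_0$ is diffeomorphic to $D^2\times S^2$, and performs surgery on the core circle with the framing opposite to the product framing. The others are $N_+=N_0\#\CP$ and $N_-=N_0\#\CPb$.
\end{lem}

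\Pf Let $B=\{|x|\le\delta\}$ and $p_\pm=(0,0,\pm\delta/2)$. Let $B_\pm$ be the balls of radius $\delta/4$ about $p_\pm$. Let $P$ be the principal circle bundle over $B\setminus\{p_+,p_-\}$ with Euler number $\pm1$ on $\partial B_\pm$.

The total Euler number is zero, so we may trivialize $P$ near $\partial B$. Over $B_\pm\setminus\{p_\pm\}$, identify $P$ with the pullback of the Hopf bundle, with the circle action reversed for one of the two signs. Choose a connection form $\alpha$, independent of $\ell$, which is the product connection near $\partial B$ and is $\pm\alpha_0$ over the two punctured balls. Consider the adiabatic metrics
\[ g_\ell=dx^2+\ell^2\alpha^2. \]

Near $\partial B$ this is the metric of the tube. In a local trivialization, with a fiber coordinate $t$ of period $\ell$, it equals $dx^2+(dt+\ell A)^2$ for a $1$-form $A$ independent of $\ell$. Therefore, over a compact subset of $B\setminus\{p_+,p_-\}$, it differs from the Euclidean metric by $O(\ell)$ in $C^2$, in finitely many fixed trivializations.

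Now replace the part over each $B_\pm$ by the region $\{r\le\delta/4\}$ of a metric (\ref{nut}), where $r=|x-p_\pm|$. On $\delta/8\le r\le\delta/4$, in the same trivializations, that metric is
\[ U^{-1}dr^2+(r^2-\nu^2)g_{S^2}+U(dt+\ell A)^2. \]
This too differs from the Euclidean metric by $O(\ell)$ in $C^2$. Interpolate between it and $g_\ell$ with a fixed cutoff function on this annulus. The result is Ricci flat where $r\le\delta/8$ and has curvature $O(\ell)$ elsewhere.

A point outside the two inserted regions reaches the boundary along the horizontal lift of a segment that moves straight away from the $x_3$-axis. This path has length at most $\delta$. Together with (\ref{radial}), this gives (iii). So we have a filling for each choice of the two pieces.

Let $N_0$ be the filling with two Taub-NUT pieces. To identify it, let the circle act on $D^2\times S^2$ diagonally, by
\[ e^{is}\cdot(z,y)=(e^{is}z,R_sy). \]
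Write $y=(w,h)\in\mathbb C\times\R$. The map
\[ (z,y)\longmapsto\big(w\bar z,\ h\sqrt{1+|z|^2}\big) \]
identifies the orbit space with a solid ellipsoid. There are two fixed points, which map to the foci. Near each of them the action is the Hopf action on a $4$-ball, and elsewhere it is free.

Remove invariant balls about the fixed points. What remains is a principal circle bundle over a $3$-ball with two holes, with Euler numbers $+1$ and $-1$ on the inner spheres. It is therefore isomorphic to the part of $P$ outside $B_\pm$. Diffeomorphisms of $S^2$ are isotopic to isometries, and maps $S^2\to S^1$ are null-homotopic. So the isomorphism can be made linear on the inner $3$-spheres, and it extends over the balls. This proves $N_0\cong D^2\times S^2$.

On the outer boundary, the same two facts show that, up to isotopy and an isometry of $S^2$, the identification with $\partial T$ is the equivariant trivialization
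\[ (e^{is},y)\longmapsto(e^{is},R_{-s}y). \]
The loop $s\mapsto R_{-s}$ generates $\pi_1(SO(3))$. Hence the framing is opposite to the product framing.

Finally, use the Taub-bolt piece at one of the points $p_\pm$. This replaces a $4$-ball in $N_0$ by the disc bundle with the same boundary, which is a connected sum with $\CP$ or $\CPb$. The Euler numbers at $p_+$ and $p_-$ are opposite, so both orientations occur. \qed

\begin{defn}\label{def}
A closed $4$-manifold $M$ {\em collapses along a tube} if there are constants $\delta,D>0$ and metrics $g_\ell$ on $M$, for all small $\ell>0$, such that
\[ \diam(M,g_\ell)\le D,\qquad \lim_{\ell\to0}\|\Ric_{g_\ell}\|_\infty=0, \]
and $(M,g_\ell)$ contains an isometric copy of $T(\delta,0,\ell)$.
\end{defn}

Such a manifold is almost Ricci flat. The tube lets us repeat the construction.

\begin{prop}\label{sum}
If a closed oriented simply connected $4$-manifold $M$ collapses along a tube, then so does its connected sum with each of
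\[ S^2\times S^2,\qquad \CP\#\CPb,\qquad 2\CP\#\CPb,\qquad \CP\#2\CPb. \]
\end{prop}

\Pf The tube $T(\delta,0,\ell)$ contains two disjoint copies of $T(\delta/3,0,\ell)$. Keep one of them, and replace the other by a filling from Lemma \ref{one} or Lemma \ref{two}. By (ii) and (\ref{diam}), the new metrics satisfy the conditions of Definition \ref{def}.

Since $M$ is simply connected, the core circle is isotopic to an unknot in a $4$-ball. The two surgeries on it therefore give $M\#(S^2\times S^2)$ and $M\#\CP\#\CPb$, in some order \cite[Section 5.2]{gs}. The Schwarzschild filling and $N_0$ realize both surgeries. So for each $\ell$ we can choose the filling that gives the desired manifold.

The filling $N_+$ adds a further copy of $\CP$ to the manifold given by $N_0$. Since
\begin{equation}\label{dissolve}
(S^2\times S^2)\#\CP\cong2\CP\#\CPb,
\end{equation}
the result is $M\#2\CP\#\CPb$ in either case. In the same way, $N_-$ gives $M\#\CP\#2\CPb$. \qed

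\sect{Collapsing the sphere and the $K3$ surface}

We start with a flat $3$-manifold. Let $G$ be the group of isometries of $\R^3$ generated by
\begin{eqnarray*}
\gamma_1(x)&=&(x_1+\tfrac12,\ \tfrac12-x_2,\ -x_3),\\
\gamma_2(x)&=&(-x_1,\ x_2+\tfrac12,\ \tfrac12-x_3),\\
\gamma_3(x)&=&(\tfrac12-x_1,\ -x_2,\ x_3+\tfrac12).
\end{eqnarray*}
The quotient $Y=\R^3/G$ is the Hantzsche-Wendt manifold. The rotation $\sigma(x)=(x_3,x_1,x_2)$ permutes the generators cyclically under conjugation. So it induces an isometry of $Y$ of order three, which fixes the image $p$ of the origin.

We need three known facts.
\begin{enumerate}
\item[(1)] The map $Y\to Y/\langle\sigma\rangle$ is the threefold cyclic cover of $S^3$ branched along the figure-eight knot \cite{du,zi}.
\item[(2)] For a knot $K\subset S^3$ and $q\ge1$, the $q$-twist spin of $K$ is a smooth $2$-sphere in $S^4$. Its exterior is the mapping torus of the canonical covering transformation on the $q$-fold cyclic branched cover of $K$, with an invariant ball about a branch point removed (Zeeman \cite{ze}).
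\item[(3)] Any manifold obtained by gluing $D^2\times S^2$ to the exterior of a twist-spun knot is diffeomorphic to $S^4$. There are at most two such manifolds by Gluck \cite{gl}, and both are $S^4$ by Gordon \cite{go}.
\end{enumerate}

\begin{prop}\label{s4}
The standard $4$-sphere collapses along a tube.
\end{prop}

\Pf Consider the flat mapping torus
\[ Y_\ell=(Y\times\R)\big/\,(y,t)\sim(\sigma y,t+\ell). \]
Its diameter is at most $\diam(Y)+\ell$. For a small fixed $\delta$, the ball of radius $\delta$ about $p$ is Euclidean, and $\sigma$ acts on it as a rotation by $2\pi/3$. Hence $Y_\ell$ contains the tube $T(\delta,\frac13,\ell)$. Replace this tube by the Kerr filling of Lemma \ref{one}. We obtain a closed manifold $M$ with metrics of bounded diameter and $\|\Ric\|_\infty=O(\ell)$.

Choose a Euclidean ball $B'\subset Y$ of radius $\delta'$ such that $B'$, $\sigma B'$ and $\sigma^2B'$ are disjoint from each other and from the ball about $p$. The image of $B'\times\R$ in $Y_\ell$ is a copy of $T(\delta',0,3\ell)$, and it is untouched by the replacement. So $M$ collapses along a tube.

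The mapping tori of $\sigma$ and $\sigma^{-1}$ are diffeomorphic. By (1) and (2), the complement of $T(\delta,\frac13,\ell)$ in $Y_\ell$ is therefore the exterior of the $3$-twist spin of the figure-eight knot. By (3), $M$ is diffeomorphic to $S^4$. \qed

\Rk One can check without knot theory that $M$ is a homotopy sphere. We have $\chi(M)=\chi(Y_\ell)+2=2$. The surgery kills the loop through $p$, so $\pi_1(M)$ is the quotient of $G$ in which $\gamma_1=\gamma_2=\gamma_3=\gamma$. The relations $\gamma_1\gamma_2\gamma_3=1$ and $\gamma_1\gamma_2^2\gamma_1^{-1}=\gamma_2^{-2}$ then give $\gamma^3=\gamma^4=1$. Hence $\pi_1(M)$ is trivial.
\medskip

For $K3$ we use the Kummer construction with Eguchi-Hanson metrics \cite{pa2}, on a torus with one short factor.

\begin{prop}\label{kummer}
The $K3$ surface collapses along a tube.
\end{prop}

\Pf Let $\ell<1$, and give the flat torus $(\R^3/\Z^3)\times S^1_\ell$ a parallel orthogonal complex structure. Its quotient by $\pm1$ has sixteen singular points. The balls of radius $\ell/5$ about them are disjoint, and each is isometric to a ball in $\mathbb C^2/\pm1$.

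The Eguchi-Hanson metric with parameter $b$ is a Ricci flat metric on the minimal resolution of $\mathbb C^2/\pm1$. For $r\ge2b$ it differs from the flat metric by a tensor $h$ with
\[ |\partial^ih|\le Cb^4r^{-4-i},\qquad i\le2; \]
see \cite{egh}. Take $b=\ell^2$. Insert this metric at each singular point, and interpolate with the flat metric on $\ell/10\le r\le\ell/5$. The curvature on these annuli is $O(b^4\ell^{-6})=O(\ell^2)$, and the metric is Ricci flat elsewhere. The manifold is a Kummer surface, hence diffeomorphic to $K3$. Each inserted region has diameter $O(\ell)$, so the total diameter stays bounded.

Finally, fix a closed Euclidean ball $B\subset\R^3/\Z^3$ disjoint from $-B$. For small $\ell$, the tube $B\times S^1_\ell$ embeds in the quotient and misses the inserted regions. \qed

\sect{Proof of the theorems}

\noindent{\bf Proof of Theorem \ref{list}:} By Propositions \ref{s4} and \ref{kummer}, $M_0$ collapses along a tube. Suppose first that $l\le k\le2l$. Apply Proposition \ref{sum}
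\begin{itemize}
\item $j$ times with $S^2\times S^2$,
\item $k-l$ times with $2\CP\#\CPb$,
\item $2l-k$ times with $\CP\#\CPb$.
\end{itemize}
The result is the required manifold. It collapses along a tube, so it is almost Ricci flat. If $k\le l\le2k$, exchange the roles of $\CP$ and $\CPb$. \qed

\noindent{\bf Proof of Theorem \ref{main}:} For simply connected closed $4$-manifolds, being spin means that the intersection form is even. This property and $|\tau|$ are unchanged by homeomorphisms and by connected sum with $S^2\times S^2$. So the negative statements follow from Proposition \ref{obs}.

For (a) we use Wall's theorem \cite{wa}: two closed simply connected smooth $4$-manifolds with isomorphic intersection forms become diffeomorphic after connected sum with sufficiently many copies of $S^2\times S^2$. Recall also that an indefinite unimodular form is determined by its rank, signature and parity.

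If $M$ is not spin, then $M\#(S^2\times S^2)$ has the form of $k\CP\#l\CPb$ for some $k,l\ge1$. By Wall's theorem and (\ref{dissolve}),
\[ M\#(j+1)(S^2\times S^2)\cong(k+j)\CP\#(l+j)\CPb \]
for all large $j$. For large $j$ the right side is covered by Theorem \ref{list}.

If $M$ is spin and $|\tau|\le16$, then by Rokhlin's theorem we can orient $M$ so that $\tau=0$ or $\tau=-16$. The form of $M\#3(S^2\times S^2)$ is then that of $M_0\#i(S^2\times S^2)$ for some $i\ge0$, with $M_0=S^4$ or $M_0=K3$ respectively. Wall's theorem and Theorem \ref{list} again apply.

For (b), orient $M$ in the same way. If $\tau=0$, its form is that of $S^4\#i(S^2\times S^2)$ for some $i\ge0$. If $\tau=-16$, Donaldson's theorems \cite{do1,do2} show that $b_2^+(M)\ge3$, so its form is that of $K3\#i(S^2\times S^2)$. By Freedman's classification \cite{fr}, $M$ is homeomorphic to the corresponding connected sum. That manifold is almost Ricci flat by Theorem \ref{list}. \qed

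\noindent{\bf Proof of Corollary \ref{k3}:} The manifold is almost Ricci flat by Theorem \ref{list}, and $\hat A=-\tau/8=2$. Suppose it had a metric with $S\ge0$. There would be a nonzero harmonic spinor, and by the Lichnerowicz formula it would be parallel. The metric would then be Ricci flat, with one of $W^\pm$ equal to zero \cite{hi}. Formula (\ref{ht}) would give $2\chi=3|\tau|=48$. But $\chi=24+2j$. \qed

\noindent{\bf Proof of Theorem \ref{spheres}:} In dimensions two and three, the Ricci tensor controls the full curvature tensor. An almost Ricci flat manifold is then aspherical by Gromov's theorem \cite{gr1}, which excludes $S^2$ and $S^3$.

For $n\ge4$ we prove the following by induction: for every $\epsilon>0$ there is a metric on $S^n$ with $\|\Ric\|_\infty\diam^2<\epsilon$ which is flat on some open set. The case $n=4$ follows from Proposition \ref{s4}.

Given such a metric on $S^n$, choose a closed Euclidean ball $B$ of radius $\delta$ in the flat set, leaving part of that set outside $B$. The product $S^n\times S^1_\ell$ contains the tube $B\times S^1_\ell=T(\delta,0,\ell)$. Replace it by the Schwarzschild filling of Lemma \ref{one}.

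By the disc theorem, the embedding of $B$ is isotopic to a standard one. So the new manifold is
\[ (D^n\times S^1)\cup(S^{n-1}\times D^2)=\partial(D^n\times D^2)=S^{n+1}. \]
Its metric is flat on an open set. Compared with the metric on $S^n$, the norm of the Ricci tensor has increased by at most $O(\ell)$, and by (\ref{diam}) the diameter has increased by at most $(6+\pi)\delta+2\ell$. Choose first $\delta$ and then $\ell$ small. The strict inequality $\|\Ric\|_\infty\diam^2<\epsilon$ is then preserved. \qed

\end{document}
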